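\documentclass[11pt]{article}
\usepackage{amsfonts,latexsym,amssymb,amsmath}
\newenvironment{proof}{\par\noindent\emph{Proof.}\ }{\hfill$\Box$\par}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\begin{document}
\title{A Hurwitz Bound for Algebraic Solutions\\ of the Schlesinger Equations of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We attach a limit type to sequences of finite braid orbits. With its help we prove that, for any fixed rank and number of poles, an algebraic solution of the Schlesinger equations whose variety is of general type has at most a constant times its canonical volume many branches. For four poles this means that a solution of genus $g\geq2$ has at most $C(g-1)$ branches, where $C$ depends only on the rank. We also describe the solutions of genus $0$ and $1$, and those of bounded gonality.
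\vspace{24pt}\\
{\bf Short title}: A Hurwitz Bound for Algebraic Solutions
\end{abstract}

\section{Introduction}
\label{sec:intro}
The method of $RS$-transformations builds algebraic solutions of the sixth Painlev\'e equation from rational coverings of the sphere. In \cite{K}, A.~V.~Kitaev sorted these coverings into series according to their divisor type, and used the Riemann--Hurwitz formula to show that the series $\langle2,3,7\rangle$ and $\langle2,3,8\rangle$ are finite. Behind this work stands a general question: how many algebraic solutions do the equations of isomonodromy deformations have, and how complicated can they be?

For $2\times2$ Fuchsian systems the answer is now known. With four poles, O.~Lisovyy and Yu.~Tykhyy \cite{LT} showed that the list consists, up to equivalence, of four continuous families, the Picard solutions, and 45 exceptional solutions. The case of more poles was completed by Y.~H.~J.~Lam, A.~Landesman and D.~Litt \cite{LLL} and by S.~Bronstein and A.~Maret \cite{BM}, after K.~Diarra \cite{Di} had classified the pull-back solutions. For $r\times r$ systems with $r\geq3$ the problem is largely open; see the survey \cite{Li}, and \cite{BLM} for a recent classification of the fixed points with values in $PU(2,1)$. The theorem of \cite{LL} applies in any rank, but only to systems on curves of large genus.

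The number of branches of an algebraic solution cannot be bounded in terms of the rank alone, as the Picard solutions show. These, however, live on modular curves, whose genus grows in proportion to the degree. In this paper we prove that such growth is the rule in every rank.

More precisely, fix the rank $r$ and the number $n$ of poles. An algebraic solution with $N$ branches is single-valued on a variety $Y$ of dimension $n-3$. In Section~\ref{sec:general} we prove that, whenever $Y$ is of general type,
\begin{equation}
\label{eq:intro}
N\leq C(r,n)\,\vol(Y),
\end{equation}
where $\vol$ is the canonical volume. The constant does not depend on the local exponents or on the monodromy group. Hence the solutions of general type with bounded volume form finitely many algebraic families. For four poles, (\ref{eq:intro}) says that \emph{a solution of genus $g\geq2$ has at most $C(r)(g-1)$ branches}.

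Section~\ref{sec:small} deals with the remaining genera. With four poles, a solution of genus $0$ or $1$ either has a bounded number of branches or comes from a covering of one of finitely many Euclidean orbifolds. A solution of bounded gonality is expressible through two radicals over a field of bounded degree, and a similar statement holds for any $n$. We show that the Euclidean series occur already in rank $3$. Thus for four poles, in every rank, the solutions of a given genus form finitely many families together with these series. As far as we know, no such finiteness theorem was available for $r\geq3$.

The proofs rest on Section~\ref{sec:type}. There we show that any sequence of finite orbits has a subsequence which behaves asymptotically like a tower of Galois coverings of one fixed variety. The ramification indices of this tower play the part of the divisor type of \cite{K}.

Inequality~(\ref{eq:intro}) has the form of the Hurwitz bound $84(g-1)$ and of its extension to higher dimensions by C.~Hacon, J.~McKernan and C.~Xu \cite{HMX}. Those bounds concern Galois coverings, whereas the coverings defined by algebraic solutions need not be Galois. For \emph{linear} monodromy actions, the growth of genus and gonality was studied by A.~Cadoret and A.~Tamagawa \cite{CT1,CT2}, and by J.~Ellenberg, C.~Hall and E.~Kowalski \cite{EHK}. W.~Chen \cite{Ch} computed the genus for the Markoff surface modulo a prime. We borrow several ideas. Limits of stabilizers are the invariant random subgroups of \cite{AGV}, and choosing a minimal algebraic set of positive measure is a standard device (cf.~\cite{Hr}). The count of pluricanonical forms follows the scheme of Y.-S.~Tai \cite{Ta}. The link between gonality and eigenvalues is used in \cite{EHK}. We replace the expansion hypothesis of that paper by N.~Korevaar's method \cite{Ko,GNY} and a recurrence argument in the spirit of \cite{BS}.

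We should say what is not proved. We do not obtain the full analogue of \cite{LT}, namely that only finitely many families remain when the solutions of Picard type are set aside and the genus is unrestricted. Our constants are not explicit. For $n\geq5$, the varieties which are not of general type are treated only under the gonality hypothesis of Theorem~\ref{thm:gon}.

\section{Limit Type of a Sequence of Finite Orbits}
\label{sec:type}
We first recall the equations. Let $n\geq4$, $t_1=0$, $t_2=1$, $t_n=\infty$, and $t=(t_3,\dots,t_{n-1})$. Isomonodromy deformations of the $r\times r$ system
\begin{equation}
\label{eq:fuchs}
\frac{d\Psi}{dz}=\sum_{j=1}^{n-1}\frac{A_j}{z-t_j}\,\Psi
\end{equation}
are governed by the Schlesinger equations
\begin{equation}
\label{eq:schl}
\frac{\partial A_j}{\partial t_k}=\frac{[A_j,A_k]}{t_j-t_k}\quad(j\neq k),\qquad
\sum_{j=1}^{n-1}\frac{\partial A_j}{\partial t_k}=0,\qquad 3\leq k\leq n-1.
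\end{equation}
The variable $t$ runs over $B=M_{0,n}$. The group $\Gamma=\pi_1(B)$ acts by braiding on the affine variety $X$ of semisimple $r$-dimensional representations of the fundamental group of the $n$-punctured sphere, taken up to conjugation. A finite orbit $O\subset X$ defines a connected unramified covering $B_O\to B$ of degree $|O|$. We write $Y_O$ for a smooth projective model of $B_O$.

Solutions of (\ref{eq:schl}) are considered up to simultaneous conjugation. Suppose that the monodromy is irreducible, and that no two eigenvalues of the same residue differ by a nonzero integer. Two systems (\ref{eq:fuchs}) of this kind with the same poles, exponents and monodromy differ by a gauge transformation which is holomorphic on the whole sphere, hence constant. So the branches of a solution correspond bijectively to the points of the orbit $O$ of its monodromy. In particular, an algebraic solution has $|O|$ branches, and its function field is $\mathbb C(Y_O)$. Conversely, every finite orbit gives an algebraic isomonodromy deformation up to a rational gauge transformation \cite[Corollary~B]{Co}. We state our theorems for finite orbits, so that no assumption on the exponents is needed.

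It costs nothing to work more generally. From now on $B$ is any smooth connected quasi-projective complex variety of dimension $m\geq1$, and $\Gamma=\pi_1(B)$ acts by automorphisms on a Noetherian commutative ring $\mathcal R$. A \emph{finite orbit} is a finite orbit of $\Gamma$ in $\mathrm{Hom}(\mathcal R,\Bbbk)$, where $\Bbbk$ is a commutative ring which may vary with the orbit. For (\ref{eq:schl}) we take $\mathcal R=\mathbb C[X]$ and $\Bbbk=\mathbb C$.

Let $\Gamma_0\subset\Gamma$ be a subgroup of finite index, and let $\Lambda$ be a normal subgroup of $\Gamma_0$. We call a sequence of finite orbits $O_1,O_2,\dots$ a \emph{series of limit type} $(\Gamma_0,\Lambda)$ if there are $\Gamma_0$-orbits $O_i^0\subset O_i$ with the following properties:
\begin{enumerate}
\item[(a)] the stabilizer in $\Gamma$ of each point of $O_i^0$ lies in $\Gamma_0$;
\item[(b)] $\Lambda$ acts trivially on $O_i^0$;
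\item[(c)] each $\gamma\in\Gamma_0\setminus\Lambda$ fixes $o(|O_i^0|)$ points of $O_i^0$ as $i\to\infty$.
\end{enumerate}
Let $B_0\to B$ be the covering defined by $\Gamma_0$. Property (a) means that $|O_i|=[\Gamma:\Gamma_0]\,|O_i^0|$, and that $B_{O_i}$ is the covering of $B_0$ defined by $O_i^0$.

\begin{theorem}
\label{thm:type}
Every infinite sequence of finite orbits has a subsequence which is a series.
\end{theorem}
\begin{proof}
For a subgroup $H\subset\Gamma$, let $I_H\subset\mathcal R$ be the ideal generated by all $\gamma f-f$ with $\gamma\in H$ and $f\in\mathcal R$. A point of $\mathrm{Hom}(\mathcal R,\Bbbk)$ is fixed by $H$ if and only if it annihilates $I_H$. Put
$$
\overline H=\{\gamma\in\Gamma:\ \gamma f-f\in I_H\ \text{for all}\ f\in\mathcal R\}.
$$
This is a subgroup containing $H$, and $I_{\overline H}=I_H$. So $H$ and $\overline H$ have the same fixed points. Call $H$ \emph{closed} if $\overline H=H$. Conjugates of closed subgroups are closed.

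A closed subgroup is determined by its ideal. Since $\mathcal R$ is Noetherian, closed subgroups satisfy the ascending chain condition, and each of them is the closure of a finitely generated subgroup. In particular there are countably many of them. Write $O^H$ for the set of points of $O$ fixed by $H$. After passing to a subsequence we may assume that the density
$$
\mu(H)=\lim_{i\to\infty}|O_i^H|/|O_i|
$$
exists for every closed $H$, and hence for every $H$. It is invariant under conjugation, and the closure of the trivial subgroup has density $1$.

Choose $\Lambda$ maximal among the closed subgroups of positive density. All its conjugates are then maximal too. By maximality,
\begin{equation}
\label{eq:max}
\mu(\langle\Lambda,\gamma\rangle)=0\qquad\text{for every }\gamma\notin\Lambda.
\end{equation}
Of two distinct conjugates $\Lambda'$ and $\Lambda''$, neither contains the other. Therefore $|O_i^{\Lambda'}\cap O_i^{\Lambda''}|=o(|O_i|)$. It follows that $\Lambda$ has at most $1/\mu(\Lambda)$ conjugates, so its normalizer $\Gamma_0$ has finite index.

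Put $O_i^0=O_i^\Lambda$. This set is nonempty for large $i$. The points of $O_i$ which are fixed by two distinct conjugates of $\Lambda$ form a $\Gamma$-invariant subset of size $o(|O_i|)$. Since $O_i$ is a single orbit, this subset is empty for large $i$. We discard the finitely many other indices.

If $x$ and $\gamma x$ both lie in $O_i^0$, then $\gamma x$ is fixed by $\Lambda$ and by $\gamma\Lambda\gamma^{-1}$, so $\gamma\in\Gamma_0$. This shows that $O_i^0$ is a $\Gamma_0$-orbit and proves (a). Property (b) holds by definition, and (c) follows from (\ref{eq:max}).
\end{proof}

\begin{remark}{\rm
Let $\gamma\in\Gamma_0$ have order $k\leq\infty$ in $\Gamma_0/\Lambda$. By (b), the cycles of $\gamma$ on $O_i^0$ have length at most $k$. By (c), for each fixed $e<k$ the cycles of length $e$ contain only $o(|O_i^0|)$ points. So over each boundary divisor of $B_0$ the ramification is asymptotically uniform, as it would be for Galois coverings.}
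\end{remark}

\section{Classification of Solutions of General Type}
\label{sec:general}
The \emph{canonical volume} of a smooth projective $m$-fold $Y$ is the birational invariant
$$
\vol(Y)=\limsup_{w\to\infty}\frac{m!}{w^m}\,h^0(Y,wK_Y).
$$
The variety $Y$ is of general type when $\vol(Y)>0$. For a curve of genus $g\geq2$ the volume is $2g-2$.

\begin{theorem}
\label{thm:hurwitz}
There is a constant $C$, depending only on $B$ and on the action of $\Gamma$ on $\mathcal R$, such that
$$
|O|\leq C\vol(Y_O)
$$
for every finite orbit $O$ with $Y_O$ of general type.
\end{theorem}
\begin{proof}
Otherwise there are orbits $O_i$ with $0<\vol(Y_{O_i})<|O_i|/i$. By Theorem~\ref{thm:type} we may assume that they form a series. Replace $B$ by $B_0$ and $O_i$ by $O_i^0$. This keeps the varieties $Y_{O_i}$ and divides the degrees by a fixed number. Now $\Lambda$ is normal in $\Gamma$. We shall obtain a contradiction by proving that
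\begin{equation}
\label{eq:goal}
\liminf_{i\to\infty}\ \vol(Y_{O_i})/|O_i|>0.
\end{equation}

\emph{Notation.} Let $\overline B$ be a smooth projective compactification of $B$ with simple normal crossing boundary $\Delta$. Let $K$ be its canonical divisor and $A$ an ample divisor. A divisorial valuation $D$ of $\mathbb C(B)$ has a log discrepancy $a_D$ with respect to $(\overline B,\Delta)$, which is a nonnegative integer \cite[Section~2.3]{KM}.

The valuations with $a_D=0$ are the monomial valuations at the strata of $\Delta$. Their weights are positive integers with sum $\ord_D\Delta$. So for each integer $b$ the set
$$
\mathcal D_b=\{D:\ a_D=0,\ \ord_D\Delta<b\}
$$
is finite. After a sequence of blow-ups of strata $\pi:B'\to\overline B$, all its elements become components of the simple normal crossing divisor $B'\setminus B$. For $D\in\mathcal D_b$, let $\gamma_D\in\Gamma$ be a small loop around $D$, and let $k_D$ be its order in $\Gamma/\Lambda$. We put $1/\infty=0$.

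Let $O$ be a member of the series, and let $f:Z\to B'$ be the normalization of $B'$ in $B_O$. The preimages of a general point of $D\in\mathcal D_b$ correspond to the cycles of $\gamma_D$ on $O$. The ramification indices are the lengths of these cycles, so they do not exceed $k_D$.

A rational $w$-canonical form $\omega$ on $Y_O$ may be regarded as a rational section $s$ of the pull-back of $w(K+\Delta)$. Let $E$ be a divisorial valuation of $\mathbb C(Y_O)$, lying over $D$ with ramification index $e$. The ramification formula gives
\begin{equation}
\label{eq:ord}
\ord_E\omega=\ord_Es+w(ea_D-1).
\end{equation}
The form $\omega$ is holomorphic on $Y_O$ if and only if this number is nonnegative for all $E$.

\emph{Step 1: use of the first member.} We may choose the model $Y_{O_1}$ so that it maps to $\overline B$. Its canonical divisor is big. Hence, for some rational $\eta>0$ and some $w$, there is a nonzero holomorphic $w$-canonical form on $Y_{O_1}$ with values in the pull-back of $-w\eta A$. Let $s$ be the corresponding section of the pull-back of $w(K+\Delta-\eta A)$.

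For a prime divisor $D$ on $\overline B$ itself, either $a_D=0$ or $a_D=e=1$. By (\ref{eq:ord}), $s$ is therefore regular in codimension one on the normalization of $\overline B$ in $B_{O_1}$, and so it is regular everywhere. Again by (\ref{eq:ord}), $\ord_Es\geq w$ whenever $a_D=0$.

Now fix $b$ so large that $L=\eta A-\Delta/b$ is ample, and fix $B'$ accordingly. Write $\mathcal D=\mathcal D_b$. Push the divisor of $s$ forward from the normalization of $B'$ to $B'$. The coefficient of $D\in\mathcal D$ in the result is at least $w$ times the number of cycles of $\gamma_D$ on $O_1$, hence at least $w|O_1|/k_D$. Dividing by $w|O_1|$, we get an effective $\mathbb Q$-divisor $G$ on $B'$ with
\begin{equation}
\label{eq:decomp}
\pi^*(K+\Delta)\ \sim_{\mathbb Q}\ \pi^*L+\frac1b\,\pi^*\Delta+\sum_{D\in\mathcal D}\frac1{k_D}\,D+G.
\end{equation}
Nothing in this relation depends on $i$.

\emph{Step 2: construction of holomorphic forms.} Let $O=O_i$, let $f:Z\to B'$ be as above, and let $w$ be sufficiently divisible. Call a prime divisor $E\subset Z$ over $D\in\mathcal D$ \emph{bad} if its ramification index satisfies $e<b$ and $e<k_D$. Let $F_D$ be the part of $f^*D$ supported on the bad components.

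Take a section $\sigma$ of $wf^*\pi^*L$ which vanishes on $wF_D$ for every $D\in\mathcal D$. Multiply it by the canonical section of $w$ times the pull-back of the last three terms of (\ref{eq:decomp}). We obtain a regular section $s$ of $wf^*\pi^*(K+\Delta)$, and we claim that the corresponding form $\omega$ is holomorphic.

If $a_D\geq1$, then $\ord_E\omega\geq0$ by (\ref{eq:ord}). If $a_D=0$, we need $\ord_Es\geq w$, and there are three cases.
\begin{itemize}
\item If $D\notin\mathcal D$ or $e\geq b$, the term $\pi^*\Delta/b$ contributes $(w/b)\,e\ord_D\Delta\geq w$.
\item If $D\in\mathcal D$ and $e=k_D$, the term $D/k_D$ contributes $w$.
\item Otherwise $E$ is bad, and $\ord_E\sigma\geq we\geq w$.
\end{itemize}
This proves the claim. The map $\sigma\mapsto\omega$ is linear and injective.

\emph{Step 3: the number of conditions.} Since $L$ is ample, for fixed $i$ and $w\to\infty$ we have
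\begin{equation}
\label{eq:RR}
h^0(Z,wf^*\pi^*L)=|O|\,L^m\,\frac{w^m}{m!}+o(w^m).
\end{equation}

Near any of its points, $Z$ is a finite quotient of a Kummer covering of a polydisc in $B'$. The preimage of $D$ in such a Kummer covering is irreducible. Hence $f^{-1}(D)$ is locally irreducible, and its irreducible components are pairwise disjoint. So $F_D$ is a Cartier divisor which coincides with $f^*D$ near its support.

Further, $f_*F_D=\delta_DD$, where $\delta_D$ is the number of points of $O$ in cycles of $\gamma_D$ of length less than $\min(b,k_D)$. By property (c),
\begin{equation}
\label{eq:delta}
\delta_D=o(|O_i|)\qquad\text{as }i\to\infty.
\end{equation}
By the restriction sequences for $F_D$, vanishing on $wF_D$ imposes at most
\begin{equation}
\label{eq:cond}
\sum_{j=0}^{w-1}h^0\bigl(F_D,\,f^*(w\pi^*L-jD)\bigr)
\end{equation}
linear conditions on $\sigma$.

Choose very ample divisors $H_1$ and $H_2$ on $B'$ such that $H_1-\pi^*L$ is ample and $H_2+D$ is base point free for all $D\in\mathcal D$. Put $H=H_1+H_2$. For sufficiently divisible $w$, the divisor
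$$
wH-(w\pi^*L-jD)=w(H_1-\pi^*L)+(w-j)H_2+j(H_2+D)
$$
is base point free. The pull-back of a general section of it does not vanish at the associated points of $F_D$. Multiplication by this section shows that each term of (\ref{eq:cond}) is at most
$$
h^0(F_D,wf^*H)=\delta_D\,(H^{m-1}\cdot D)\,\frac{w^{m-1}}{(m-1)!}+o(w^{m-1}).
$$
Subtract these conditions from (\ref{eq:RR}) and let $w\to\infty$. We get
$$
\vol(Y_{O_i})\ \geq\ |O_i|\,L^m-m\sum_{D\in\mathcal D}\delta_D\,(H^{m-1}\cdot D).
$$
Since $L^m>0$, this and (\ref{eq:delta}) give (\ref{eq:goal}).
\end{proof}

The linear order of the bound cannot be improved. Indeed, as in Step~1, every holomorphic $w$-canonical form is a regular section of the pull-back of $w(K+\Delta)$. So $\vol(Y_O)/|O|$ is also bounded from above.

\begin{proposition}
\label{prop:families}
Fix $r$, $n$ and $v>0$. The points of $X$ with a finite orbit $O$ such that $0<\vol(Y_O)\leq v$ form finitely many irreducible locally closed subvarieties. On each of them the covering $B_O\to B$ is constant. In particular, for four poles the algebraic solutions of rank $r$ and of a given genus $g\geq2$ form finitely many algebraic families.
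\end{proposition}
\begin{proof}
By Theorem~\ref{thm:hurwitz}, the stabilizer of such a point has index at most $Cv$. The finitely generated group $\Gamma$ has finitely many subgroups of this kind, and the stabilizer determines the covering. The points with stabilizer exactly $\Gamma'$ are obtained from the fixed locus of $\Gamma'$ by removing the fixed loci of the finitely many larger subgroups. So they form a locally closed set.
\end{proof}

\begin{remark}{\rm
Theorem~\ref{thm:hurwitz} uses nothing about $X$ except that it is affine and that $\Gamma$ acts on it algebraically. It therefore applies equally to isomonodromy deformations on any smooth algebraic family of punctured curves, of any genus and with any reductive structure group.}
\end{remark}

\section{Classification of Solutions of Small Genus and Gonality}
\label{sec:small}
Let first $B$ be a curve, for instance $B=M_{0,4}$. Consider a compact curve of genus $g_0$ with marked points carrying indices $k_j\leq\infty$. It is a \emph{Euclidean orbifold} if $2g_0-2+\sum(1-1/k_j)=0$. When the indices equal to $1$ are omitted, this is either an elliptic curve or a sphere of one of the types
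$$
\langle\infty,\infty\rangle,\quad\langle2,2,\infty\rangle,\quad\langle2,2,2,2\rangle,\quad
\langle3,3,3\rangle,\quad\langle2,4,4\rangle,\quad\langle2,3,6\rangle.
$$

\begin{theorem}
\label{thm:genus}
There is a constant $C$ with the following property. If $Y_O$ has genus $0$ or $1$ and $|O|>C$, then the covering factors as
$$
Y_O\longrightarrow\overline B_0\longrightarrow\overline B,
$$
where the second map has degree at most $C$. The curve $\overline B_0$ is a Euclidean orbifold, whose marked points are the points over $\overline B\setminus B$. The ramification indices of the first map divide the finite indices $k_j$.
\end{theorem}
\begin{proof}
Otherwise there are orbits $O_i$ of genus $g_i\leq1$, with $|O_i|>i$, which have no such factorization with $C=i$. We may assume that they form a series. Let $\gamma_j$ be the loops around the punctures of $B_0$, and let $k_j$ be their orders in $\Gamma_0/\Lambda$. By (b), the ramification indices over the $j$-th puncture divide $k_j$ when it is finite. By (c), the number of cycles of $\gamma_j$ on $O_i^0$ is $(1/k_j+o(1))|O_i^0|$. The Riemann--Hurwitz formula gives
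\begin{equation}
\label{eq:master}
\lim_{i\to\infty}\frac{2g_i-2}{|O_i^0|}=2g_0-2+\sum_j\Bigl(1-\frac1{k_j}\Bigr).
\end{equation}
So the right-hand side is at most $0$. If it were negative, the orbifold fundamental group of $\overline B_0$ would be finite. But its quotient $\Gamma_0/\Lambda$ acts transitively on the sets $O_i^0$, whose sizes are unbounded. Hence the orbifold is Euclidean, and we have a contradiction for large $i$.
\end{proof}

A Euclidean orbifold is the quotient of $\mathbb C^*$ or of an elliptic curve by a group of order at most $6$. Each of its finite coverings is dominated by a power map or by multiplication by an integer. So the solutions in Theorem~\ref{thm:genus} are parametrized by roots or by division points over one of finitely many fixed curves.

Now we turn to the gonality, that is, the least degree of a nonconstant meromorphic function on a compact curve. We need two published results. For an annulus $A=\{\rho\leq|z-a|<\rho'\}$ in $\mathbb C$, with $\rho\geq0$, put $2A=\{\rho/2\leq|z-a|<2\rho'\}$.
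\begin{enumerate}
\item[(i)] \cite[Theorem~1.1]{GNY} There is an absolute constant $c_0>0$ with the following property. For every nonatomic Borel measure on $\mathbb C$ of finite positive mass $M$ and every $k\geq1$, there are annuli $A_1,\dots,A_k$, each of measure at least $c_0M/k$, such that the annuli $2A_j$ are disjoint.
\item[(ii)] (N.~Varopoulos; see \cite[Theorem~3.24]{Wo}) Suppose that the simple random walk on a finitely generated group is recurrent. Then the group has a subgroup of finite index isomorphic to $\mathbb Z^a$ with $0\leq a\leq2$.
\end{enumerate}

\begin{proposition}
\label{prop:rec}
Let $U$ be a smooth connected algebraic curve, and let $\Lambda$ be a normal subgroup of $\Pi=\pi_1(U)$. Let $O_i$ be nonempty finite $\Pi$-sets on which $\Lambda$ acts trivially, and suppose that each element outside $\Lambda$ fixes $o(|O_i|)$ points. Suppose also that all connected components of the corresponding coverings have gonality at most $d$. Then $\Pi/\Lambda$ has a subgroup of finite index isomorphic to $\mathbb Z^a$ with $a\leq2$.
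\end{proposition}
\begin{proof}
Fix a finite symmetric generating set $S$ of $\Pi$. On functions on a $\Pi$-set, let $P$ be the operator of averaging over $S$. The spectrum of $1-P$ lies in $[0,2]$.

Let $O$ be one $\Pi$-orbit in $O_i$, of size $M$. Let $Y$ be the corresponding compact curve, and let $\varphi$ be a nonconstant meromorphic function on $Y$ of degree at most $d$. Fix a small disc $V\subset U$ around the base point, with area form of total mass $1$. Its lifts $V_x\subset Y$ are indexed by $x\in O$. Let $\mu$ be the lifted area measure on their union. For a real Lipschitz function $u$ on $Y$, let $\mathcal E(u)=\int_Y|\nabla u|^2$ be its Dirichlet integral, and let $\bar u(x)$ be its mean over $V_x$.

We claim that there is a constant $C_1$, depending only on $U$, $V$ and $S$, such that
\begin{equation}
\label{eq:poincare}
\|u\|_{L^2(\mu)}^2-\|\bar u\|^2\leq C_1\mathcal E(u),\qquad
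\langle(1-P)\bar u,\bar u\rangle\leq C_1\mathcal E(u).
\end{equation}
Here the norm and the scalar product of $\bar u$ are those of $\ell^2(O)$. To see this, take a lift $\widetilde V$ of $V$ to the universal covering of $U$. Take also a relatively compact connected smooth domain $\Omega$ containing $\widetilde V$ and all $s\widetilde V$, $s\in S$. For $x\in O$, pull $u$ back by the covering map which sends $\widetilde V$ to $V_x$. The Poincar\'e inequality on $\Omega$ bounds
$$
\int_{V_x}|u-\bar u(x)|^2\,d\mu+\sum_{s\in S}|\bar u(sx)-\bar u(x)|^2
$$
by a constant times the Dirichlet integral of the pull-back over $\Omega$. Sum over $x$. Each point of $Y$ is counted at most as many times as the largest number of points of $\Omega$ in a fibre over $U$. This proves (\ref{eq:poincare}).

Apply (i) to the measure $\varphi_*\mu$. Let $\psi_j$ be equal to $1$ on $A_j$, equal to $0$ outside $2A_j$, and linear in the radius in between. Its Dirichlet integral is at most $6\pi$. By conformal invariance, $\mathcal E(\psi_j\circ\varphi)\leq6\pi d$. The functions $\psi_j\circ\varphi$ are nonzero on disjoint sets. So every $u$ in their $k$-dimensional span satisfies
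$$
\mathcal E(u)\leq\theta\,\|u\|_{L^2(\mu)}^2,\qquad\theta=\frac{6\pi dk}{c_0M}.
$$
Let $0<\lambda\leq1$, and suppose that $2C_1\theta\leq\lambda$. Then (\ref{eq:poincare}) gives
$$
\|\bar u\|^2\geq\tfrac12\|u\|^2_{L^2(\mu)},\qquad
\langle(1-P)\bar u,\bar u\rangle\leq\lambda\|\bar u\|^2.
$$
By the minimax principle, $1-P$ has at least $k$ eigenvalues in $[0,\lambda]$. We may take $k=\lfloor c_0\lambda M/(12\pi C_1d)\rfloor$ when this number is positive, and in any case $0$ is an eigenvalue. So there are at least $c\lambda M$ eigenvalues in $[0,\lambda]$, where $c=c_0/(24\pi C_1d)$.

Let $\nu_i$ be the normalized counting measure of the eigenvalues of $1-P$ on $O_i$. Summing over the orbits in $O_i$, we get $\nu_i([0,\lambda])\geq c\lambda$ for $0<\lambda\leq1$.

The moment $\int(1-\lambda)^q\,d\nu_i$ is the proportion of fixed points on $O_i$, averaged over all words of length $q$ in $S$. By hypothesis it tends to the probability $p_q$ that the random walk on $\Pi/\Lambda$ is at the identity after $q$ steps. Hence $\nu_i$ converges weakly to a measure $\nu$ with moments $p_q$, and $\nu([0,\lambda])\geq c\lambda$. By Fatou's lemma,
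$$
\sum_{q\geq0}p_q=\lim_{\xi\uparrow1}\int\frac{d\nu(\lambda)}{1-\xi(1-\lambda)}
\geq\int\frac{d\nu(\lambda)}{\lambda}\geq\int_0^1\frac{\nu([0,\lambda])}{\lambda^2}\,d\lambda=\infty.
$$
The walk is recurrent, and (ii) applies.
\end{proof}

We return to $B=M_{0,n}$ and fix a base point in it. Let $U_j\subset B$, $3\leq j\leq n-1$, be the punctured line through the base point along which only $t_j$ varies. We say that an orbit $O$ has \emph{gonality at most $d$} if every component of the preimage of every $U_j$ in $B_O$ has gonality at most $d$. For $n=4$ this is the gonality of $Y_O$.

\begin{theorem}
\label{thm:gon}
For all $r$, $n$ and $d$ there is a constant $C$ with the following property. If a finite orbit $O$ has gonality at most $d$, then $\mathbb C(Y_O)$ is contained in a finite Galois extension, with nilpotent group, of a field $F$ of degree at most $C$ over $\mathbb C(t)$. For $n=4$ this extension may be taken of the form $F(u_1^{1/l_1},u_2^{1/l_2})$ with $u_1,u_2\in F$.
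\end{theorem}
\begin{proof}
As before, it suffices to find one field $F$ which works for all members of a given series of orbits of gonality at most $d$. For this it is enough to find a subgroup $\Gamma_1\supset\Lambda$ of finite index in $\Gamma_0$ with $\Gamma_1/\Lambda$ nilpotent. Indeed, we then take for $F$ the function field of the covering defined by $\Gamma_1$.

The group $\Pi_j=\pi_1(U_j)$ is the kernel of the map $\Gamma\to\pi_1(M_{0,n-1})$ which forgets $t_j$. So it is normal in $\Gamma$. By induction on $n$, the groups $\Pi_j$ generate $\Gamma$. Let $\overline\Pi_j$ be the image of $\Pi_j\cap\Gamma_0$ in $\Gamma_0/\Lambda$.

By (a), the orbits of $\Pi_j\cap\Gamma_0$ on $O_i^0$ define components of the preimage of $U_j$ in $B_{O_i}$. By (b) and (c), Proposition~\ref{prop:rec} applies to the covering of $U_j$ defined by $\Pi_j\cap\Gamma_0$. So $\overline\Pi_j$ has a subgroup of finite index isomorphic to $\mathbb Z^a$ with $a\leq2$. For $n=4$ we have $\overline\Pi_3=\Gamma_0/\Lambda$, and Kummer theory finishes the proof.

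In general, each $\overline\Pi_j$ has a characteristic abelian subgroup of finite index. These subgroups are normal in $\Gamma_0/\Lambda$, so their product is nilpotent by Fitting's theorem. It remains to check that the product has finite index. Let $\Gamma'\subset\Gamma_0$ be a normal subgroup of finite index in $\Gamma$. The quotient of $\Gamma$ by the product of the groups $\Pi_j\cap\Gamma'$ is generated by finitely many finite normal subgroups, so it is finite. Hence the product of the $\overline\Pi_j$ has finite index in $\Gamma_0/\Lambda$. For the same reason, so does the product of their abelian subgroups.
\end{proof}

Our last proposition shows that the infinite series allowed by Theorems~\ref{thm:genus} and~\ref{thm:gon} do exist.

\begin{proposition}
\label{prop:ex}
Let $f:Q\to\mathbb{CP}^1$ be a Galois covering of degree $r$, branched only over $0$, $1$, $\infty$, with indices $k_0$, $k_1$, $k_\infty$. Suppose that $Q$ has genus $h\geq1$. Then for every $l\geq2$ there is a finite orbit $O_l$ of irreducible representations of rank $r$ with four poles such that $|O_l|\geq l^{2h}$. The ramification indices of $Y_{O_l}\to\mathbb{CP}^1$ divide $k_0$, $k_1$, $k_\infty$, respectively. If $h=1$, the genus of $Y_{O_l}$ is at most $1$. If $h\geq2$, it is at least $2$ for large $l$.
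\end{proposition}
\begin{proof}
Fix $p_0\in f^{-1}(\infty)$. Let $Q_l$ be the curve of pairs $(p,\mathcal L)$, where $p\in Q$ and $\mathcal L$ is a line bundle with $\mathcal L^{l}\cong\mathcal O(p-p_0)$. It is the pull-back of multiplication by $l$ on the Jacobian. So it is the connected unramified Galois covering of $Q$ with group $H_1(Q,\mathbb Z/l)$.

Suppose that $t=f(p)\neq0,1,\infty$. Extracting the $l$-th root of the canonical rational section of $\mathcal O(p-p_0)$ gives a character $\chi$ of $\pi_1(Q\setminus\{p,p_0\})$ of order $l$. It is ramified at $p$, and it determines the pair $(p,\mathcal L)$. The $r$ Galois conjugates of $\chi$ are ramified at different points of $f^{-1}(t)$, so they are distinct. Hence $f_*\chi$ is an irreducible local system of rank $r$ on $\mathbb{CP}^1\setminus\{0,1,t,\infty\}$, and it determines $\chi$ up to Galois conjugation.

These local systems form an isomonodromic family over $Q_l$. We obtain a single orbit $O_l$ and a map $Q_l\to Y_{O_l}$ over $\mathbb{CP}^1$ of degree at most $r$. The map $Q_l\to\mathbb{CP}^1$ has degree $rl^{2h}$ and indices $k_0$, $k_1$, $k_\infty$. This proves the claims about the size and the ramification.

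If $h=1$, then $Q_l$ is elliptic. If $h\geq2$, apply Proposition~\ref{prop:rec} to $U=Q$ and the commutator subgroup of $\pi_1(Q)$. It shows that the gonality of $Q_l$ tends to infinity. If $Y_{O_l}$ had genus at most $1$, this gonality would be at most $2r$.
\end{proof}

The cyclic coverings of types $\langle3,3,3\rangle$, $\langle2,4,4\rangle$ and $\langle2,3,6\rangle$ give infinite series of genus at most $1$ in ranks $3$, $4$ and $6$. The Klein quartic, of type $\langle2,3,7\rangle$, gives an infinite series in rank $168$. For this series the Riemann--Hurwitz formula yields $|O_l|\geq84(g-1)$. So in this rank the constant in the bound $N\leq C(r)(g-1)$ is at least that of Hurwitz. These examples also show that in higher rank a bound on the ramification indices does not bound the number of branches.

\begin{remark}{\rm
We end with a digression to Hurwitz spaces. The variety $X$ has a model over $\mathbb Z$ with a finitely generated ring of invariants $\mathcal R$. Its points over any algebraically closed field are the classes of semisimple representations \cite{Se}. The ring $\Bbbk$ in Section~\ref{sec:type} was allowed to vary. So Theorems~\ref{thm:hurwitz}, \ref{thm:genus} and~\ref{thm:gon} also hold for braid orbits of absolutely irreducible tuples in $GL_r(\mathbb F_q)$, taken up to conjugation in $GL_r$. The constants are independent of $q$.}
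\end{remark}

\end{document}
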